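\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\ve}{\varepsilon}
\newcommand{\A}{\mathcal A}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]

\title[Figures of equilibrium of every genus]{Figures of equilibrium of a
homogeneous rotating liquid with a component of any genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every closed orientable surface occurs as the free surface of a
component of a homogeneous, self-gravitating liquid in uniform rotation. The
components known so far are balls and solid tori. For each $g\geq2$ and for most
small angular velocities we construct a figure of equilibrium made of a thin disc
with $g$ holes and of one small moon in each hole. The proof combines a thin
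obstacle problem, an expansion to all orders which remains valid at the edge of
the disc, and a spectral gap estimate.
\end{abstract}

\maketitle

\section{Introduction}

Write the points of $\R^3$ as $X=(x,z)\in\R^2\times\R$ and, for a bounded open set
$\Omega$, let
\[
G(X)=\frac1{4\pi|X|},\qquad V_\Omega=G*\mathbf 1_\Omega .
\]
A homogeneous incompressible liquid filling $\Omega$, subject only to its own
gravitation, can rotate rigidly about the $z$-axis with angular velocity $\omega$
when
\begin{equation}\label{eq}
V_\Omega+\tfrac12\omega^2|x|^2\quad\text{is constant on the boundary of each
component of }\Omega .
\end{equation}
Such a set is called a \emph{figure of equilibrium}. In each component the
pressure is the difference between the function in \eqref{eq} and its boundary
value. By the maximum principle it is positive if $2\omega^2<1$.

Problem \eqref{eq} goes back to Newton. Its best known solutions are the spheroids
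of Maclaurin and the ellipsoids of Jacobi, together with the figures of Poincar\'e
and Lyapunov which bifurcate from them \cite{Ch,Po}. Rings were studied by
Kowalewsky \cite{Ko}, Poincar\'e \cite{Po} and Dyson \cite{Dy}. Lichtenstein
\cite{Li} developed a rigorous existence theory which covers one or several
coaxial rings, satellites and double stars. Numerical work has added core--ring
and two-ring sequences and many detached spheroid--ring systems \cite{AKM,BH}. In
all these examples each component is a ball or a solid torus.

Lichtenstein also proved that a figure of equilibrium is symmetric about a
horizontal plane and meets each vertical line in at most one segment \cite{Li}.
Each component is therefore a thickened planar domain, and its topology is
determined by the genus of its boundary. To our knowledge it has remained open
whether this genus can be larger than one. A component of higher genus cannot be
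axisymmetric, and it cannot be reached by a small smooth deformation of a known
figure. For the two dimensional analogue, rotating vortex patches with many holes
were constructed very recently by Xue and Zhan \cite{XZ}; see also \cite{BCGHM}.

We will look for very flat figures. As $\omega\to0$ along the flat end of the
Maclaurin sequence the spheroids, with their density divided by $\omega^2$,
converge to a disc carrying a surface density. A small point mass placed in this
disc clears a hole around itself. We will balance $g$ such masses, and then
replace the perforated disc by a liquid layer of thickness of order $\omega^2$ and
each mass by a liquid ball of radius of order $\omega^{2/3}$.

\begin{theorem}\label{main}
Let $g\geq2$ and $k\geq2$ be integers, and let $m>0$ be sufficiently small. There
exist a smooth compact set $D\subset\R^2$ which is a disc with $g$ holes, a point
$P_j$ in the $j$-th hole, a density $\sigma$ positive in the interior of $D$, and
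a set $\mathcal W\subset(0,\frac12)$ with
\[
|(0,t)\setminus\mathcal W|=\mathcal O(t^k)\quad\text{as }t\to0,
\]
with the following property. For every $\omega\in\mathcal W$ problem \eqref{eq}
has a solution
\[
\Omega=\Omega_0\cup B_1\cup\dots\cup B_g
\]
with smooth boundary, where $\partial\Omega_0$ is a closed connected surface of
genus $g$ and the $B_j$ are diffeomorphic to balls. As $\omega\to0$ in
$\mathcal W$,
\[
\omega^{-2}\mathbf 1_{\Omega_0}\rightharpoonup\sigma(x)\delta_{z=0},\qquad
\omega^{-2}\mathbf 1_{B_j}\rightharpoonup m\delta_{P_j}.
\]
\end{theorem}

Together with the spheroids and the rings, this shows that Lichtenstein's theorem
is the only restriction on the topology of a component.

\begin{remark}
The moons $B_j$ have the same density as $\Omega_0$ and carry a fraction
$\mathcal O(m)$ of the total mass. This fraction can be as small as we please, but
the construction needs the moons. We do not know whether there is a
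\emph{connected} figure of genus $g\geq2$, and we make no claim about stability.
\end{remark}

Let us describe the method. The limit problem is a thin obstacle problem. We
locate the masses by a balancing formula, and we prove that the equilibrium is
nondegenerate by an identity in which every term has a sign. Holes created by
point charges are familiar in potential theory, see for instance \cite{LD}.

Two difficulties appear when the disc is given a thickness. First, the expansion
in powers of the thickness breaks down at the edge. We repair it by using
parabolic coordinates about a curve which is itself one of the unknowns. Second,
the linearized operator is resonant: already for the Maclaurin spheroids
infinitely many bifurcation points accumulate at the disc \cite{Ba}. Here we use
the scheme of Malchiodi and Montenegro \cite{MM}, see also \cite{MMP}. It consists
of constructing an approximate solution of arbitrarily high order and showing that
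the resonant eigenvalues move with a definite speed. In our case the speed is the
horizontal part of a Dirichlet integral, which we bound from below by Hardy's
inequality.

The positions of the edge and of the moons are determined within the approximate
solution, and an approximate kernel is found by differentiating that solution.
Hern\'andez and Kowalczyk \cite{HK} treat an interface in this way for the
Cahn--Hilliard equation. As a result, the last step is a contraction argument with
one fixed linear operator.

Throughout, $\xi_1=(1,0),\xi_2,\dots,\xi_g$ are the vertices of a regular polygon
on the unit circle. Sets and functions are called \emph{symmetric} if they are
invariant under the symmetries of this polygon and under $z\mapsto-z$. We identify
$\R^2$ with $\{z=0\}$.

\section{Preliminaries}

\subsection{A rotating disc with holes}

A solution of the \emph{thin obstacle problem} is a continuous superharmonic
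function, even in $z$, which is nonnegative on $\R^2$ and harmonic off its contact
set $\{u=0\}\cap\R^2$. We will use the following facts, for which we refer to
\cite{AC,ACS,KPS} and \cite[Chapter 9]{PSU}.

\begin{itemize}
\item[(T1)] Solutions are locally of class $C^{1,1/2}\cap H^2$ on each closed
half-space.
\item[(T2)] At a point of the free boundary, either $u$ vanishes at least
quadratically or the point is \emph{regular}. Near a regular point the free
boundary is an analytic curve. The $3/2$-homogeneous rescalings of $u$ at such a
point converge in $C^1$ on each half-space to
$c\operatorname{Re}(t+i|z|)^{3/2}$, where $c>0$ and $t$ is the coordinate normal
to the curve.
\item[(T3)] If $u$ is uniformly close enough to
$\operatorname{Re}(x_1+i|z|)^{3/2}$ in the unit ball, then in a fixed smaller ball
all free boundary points are regular, and the contact set is the subgraph of a
function of $x_2$ with small Lipschitz constant.
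\end{itemize}

By a finite covering, (T2) and (T3) give a stability property. Suppose that a
circle is a regular free boundary of $u$, and that solutions $u_n$ converge to $u$
uniformly near it. Then for large $n$, in a fixed annulus about the circle, the
free boundary of $u_n$ is a single regular closed curve with the contact set on
one side.

The inverse of convolution with $G$ on $\R^2$ is
\[
\A f(x)=2(-\Delta)^{1/2}f(x)
=\frac1\pi\,\mathrm{p.v.}\!\int_{\R^2}(f(x)-f(y))K(x-y)\,dy,
\qquad K(x)=|x|^{-3}.
\]
We need two explicit solutions. The first is the Maclaurin disc
\[
\sigma_*=\frac8\pi\sqrt{(1-|x|^2)_+},\qquad u_*=G*\sigma_*+\tfrac12|x|^2-1 .
\]
On $\R^2$ we have $u_*=0$ for $|x|\leq1$, and
$u_*=\pi^{-1}(\tan\vartheta-\vartheta+\vartheta\tan^2\vartheta)>0$ for
$|x|=1/\cos\vartheta>1$. Thus $u_*-z^2$ solves the thin obstacle problem, and the
unit circle is a regular free boundary.

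The second is a hole in an infinite sheet of density $\kappa>0$. Let
$R^2=m/(2\pi\kappa)$, and set
\[
H_\kappa(x)=\frac{\kappa R}{\pi}\Big(\frac{\vartheta}{\cos\vartheta}
-\sin\vartheta\Big)\ \text{ if }|x|=R\cos\vartheta<R,\qquad
H_\kappa(x)=0\ \text{ if }|x|\geq R .
\]
This function is positive in the disc $|x|<R$ and vanishes to order $3/2$ on its
boundary. Its first term is $m$ times the Green function of $\A$ in this disc, and
$\A\sqrt{(R^2-|x|^2)_+}=\pi$ there (see \cite{La}). Hence
$\A H_\kappa=m\delta_0-\kappa$ for $|x|<R$. For $|x|>R$ the function
$\A H_\kappa=-\pi^{-1}K*H_\kappa$ is radially increasing, and $\A H_\kappa$ is
continuous across $|x|=R$. Therefore
\begin{equation}\label{tail}
-\min\{\kappa,\,Cm^{3/2}|x|^{-3}\}\leq\A H_\kappa<0\qquad\text{for }|x|>R,
\end{equation}
uniformly for $\kappa$ in compact subsets of $(0,\infty)$. In particular
$G*\A H_\kappa-\frac\kappa2|z|$ solves the thin obstacle problem away from the
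origin, and $|x|=R$ is a regular free boundary.

Now let $m^{2/5}\leq d\leq\frac12$ and $P_j=d\xi_j$. Let $W$ be the smallest
nonnegative superharmonic function in $\R^3$ for which
\[
u_0=W+m\sum_jG(\cdot-P_j)+\tfrac12|x|^2-1
\]
is nonnegative on $\R^2$. Then $W=G*\sigma$, where $\sigma\geq0$ is supported in
the compact set $D=\{u_0=0\}\cap\R^2$. The function $u_0-z^2$ solves the thin
obstacle problem away from the $P_j$. By symmetry the force on each point mass is
radial. Per unit mass it equals
\[
F=\partial_{x_1}\big(u_0-mG(\cdot-P_1)\big)(P_1).
\]
To describe its linearization in $d$, let $v_0$ be harmonic off
$D\cup\{P_1,\dots,P_g\}$, zero on $D$ and at infinity, of finite energy near $D$,
and such that $v_0+m\,\xi_j\cdot\nabla G(\cdot-P_j)$ is smooth near $P_j$. We set
\[
F'=\partial_{x_1}\big(v_0+\partial_{x_1}u_0\big)(P_1).
\]

\begin{proposition}\label{disc}
For every small $m$ there is $d\in(m^{2/5},\frac12)$ such that:
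\begin{enumerate}
\item $D$ is a disc with $g$ holes, the $j$-th of which contains $P_j$; all points
of $\Gamma=\partial D$ are regular, and $\sigma>0$ in the interior of $D$;
\item $F=0$ and $F'>0$.
\end{enumerate}
\end{proposition}

\begin{proof}
\textbf{Step 1.} We prove (1) for all $d\in[m^{2/5},\frac12]$. Let $f=u_0-u_*$.
The function $-f$ is subharmonic off the unit disc, nonpositive on it and zero at
infinity, so $f\geq0$. On $\R^2$,
\begin{equation}\label{Af}
\A f=m\sum_j\delta_{P_j}+\sigma-\sigma_* .
\end{equation}
Put $\kappa=\sigma_*(P_1)$ and fix a small $\eta>0$. We claim that for small $m$
\begin{equation}\label{sandwich}
H_{\kappa+\eta}(\cdot-P_1)\leq f\leq\sum_jH_{\kappa-\eta}(\cdot-P_j)
+C_\eta m^{3/2}\qquad\text{on }\R^2 .
\end{equation}
The first inequality is the maximum principle for $\A$ on the support of the left
side, where $\sigma_*\leq\kappa+\eta$. For the second, consider the density
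\[
\bar\sigma=\sigma_*+\sum_j\big(\A H_{\kappa-\eta}(\cdot-P_j)-m\delta_{P_j}\big)
+C'_\eta m^{3/2}(1+|x|)^{-3}.
\]
Within a small distance of the $P_j$, depending only on $\eta$, we have
$\sigma_*\geq\kappa-\eta/2$. By \eqref{tail}, the term of the nearest $P_j$ is at
least $-\kappa+\eta$ there, and the other terms of the sum are
$\mathcal O(m^{3/2}d^{-3})=o(1)$. Elsewhere the last term of $\bar\sigma$
dominates the sum if $C'_\eta$ is large. So $\bar\sigma\geq0$, and $G*\bar\sigma$
competes in the definition of $W$. This proves \eqref{sandwich}.

In each half-space $f$ is the Poisson integral of its trace. Let $m\to0$ along any
sequence for which $\kappa$ converges. By \eqref{sandwich}, $u_0\to u_*$ uniformly
near the unit circle. Likewise $m^{-1/2}u_0(P_1+m^{1/2}X)$ converges, locally
uniformly off the origin, to the second explicit solution with mass one. By
stability we obtain $g+1$ regular closed free boundary curves. One is close to the
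unit circle. The others surround the $P_j$ and have diameter
$\mathcal O(m^{1/2})=o(d)$.

Outside the first curve and inside the others $u_0>0$, by stability and the lower
bounds on $f$. In the region between the curves $u_0=0$. Indeed $\Delta_xG>0$ on
$\R^2\setminus\{0\}$, so $\Delta_xu_0>0$ at the points of this region where
$u_0>0$, and there is no positive maximum. Finally, $f=0$ on $D$, and in the
interior of $D$ the function $\sigma=\sigma_*-\pi^{-1}K*f$ is nonnegative and
strictly superharmonic. Hence it is positive there.

\medskip\noindent
\textbf{Step 2.} On $\R^2$ write $f=f_0+f_1+\dots+f_g$, where $f_j$ is supported
in the $j$-th hole and $f_0$ outside the outer curve. By \eqref{sandwich},
\begin{equation}\label{sizes}
\int f_j\geq cm^{3/2}\quad(j\geq1),\qquad
\Psi_0:=\sigma_*+\A f_0\to\sigma_*\ \text{ in }C^2(|x|\leq\tfrac34).
\end{equation}
By \eqref{Af}, in the $i$-th hole
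\begin{equation}\label{Afi}
\A f_i=m\delta_{P_i}-\Psi_i,\qquad
\Psi_i=\Psi_0-\frac1\pi\sum_{j\neq0,i}K*f_j .
\end{equation}
We claim the balancing formula
\begin{equation}\label{balance}
mF=-\int f_1\,\partial_{x_1}\Psi_1 .
\end{equation}
By (T1) the function $\zeta=\A f_1-m\delta_{P_1}$ is H\"older continuous. It is
$\mathcal O(|x|^{-3})$ at infinity, and $f_1=mG(\cdot-P_1)+G*\zeta$. Near $P_1$ we
have $f_1=u_0$. Since $\partial_{x_1}G$ is odd,
\[
\mathrm{p.v.}\!\int\zeta\,\partial_{x_1}f_1=-m\,\partial_{x_1}(G*\zeta)(P_1)=-mF.
\]
On the support of $f_1$ we have $\zeta=-\Psi_1$, and integration by parts gives
\eqref{balance}.

For $d=\frac12$ we have $\partial_{x_1}\Psi_1=\partial_{x_1}\sigma_*+o(1)<0$ in
the first hole, so $F>0$. For $d=m^{2/5}$, \eqref{sizes} gives
$\partial_{x_1}\Psi_1\geq cm^{3/2}d^{-4}-C=cm^{-1/10}-C$ there, so $F<0$. The
function $W$ depends continuously on $d$ in the uniform norm and is harmonic near
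$P_1$. Hence $F$ is continuous in $d$, and it has a zero.

\medskip\noindent
\textbf{Step 3.} On $\R^2$ let $Z=\sum_{j\geq1}\xi_j\cdot\nabla f_j$ and
$r=v_0+Z$. Both functions vanish on $D$, and by (T1) they are of class $H^{1/2}$
near $\Gamma$. The singularities cancel in $r$, and
$\xi_j\cdot\nabla r(P_j)=F'$. Off $D$ we have
\[
\A Z=m\sum_j\xi_j\cdot\nabla\delta_{P_j}+e,\qquad\A r=e,
\]
with $e$ smooth. By \eqref{Afi}, in the $i$-th hole
\[
e=-\xi_i\cdot\nabla\Psi_0+\frac1\pi\sum_{j\neq0,i}(\xi_i-\xi_j)\cdot\nabla K*f_j .
\]
The identity $\langle\A Z,r\rangle=\langle\A r,Z\rangle$ reads
\[
-gmF'+\langle\A r,r\rangle=-\sum_{i\geq1}\int f_i\,\xi_i\cdot\nabla e .
\]
Symmetrizing in $i,j\geq1$ we obtain
\begin{align*}
gmF'={}&\langle\A r,r\rangle-\sum_i\int f_i\,\nabla^2\Psi_0[\xi_i,\xi_i]\\
&+\frac1{2\pi}\sum_{i\neq j}\iint f_i(x)f_j(y)\,
\nabla^2K(x-y)[\xi_i-\xi_j,\xi_i-\xi_j]\,dx\,dy .
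\end{align*}
The first term is nonnegative. The second is positive by \eqref{sizes} and the
uniform concavity of $\sigma_*$. In the third, $x-y$ is almost parallel to
$\xi_i-\xi_j$, because the holes have diameter $o(d)$. Since $K$ is strictly
convex in directions close to the radial one, this term is positive as well.
\end{proof}

From now on $m$ and $d$ are fixed, and constants may depend on them.

\subsection{Parabolic coordinates near the disc}

Near $\Gamma$ we use Fermi coordinates $x=x_\Gamma(s)+t\,n(s)$, where $n$ is the
outer normal of $D$. Choose a smooth symmetric function $\varrho$ on $\R^2$ which
is positive inside $D$, negative outside, equal to $-t$ near $\Gamma$ and constant
near infinity. Let $N=-\nabla\varrho$ and
\[
\Sigma=\{(x,b)\in\R^2\times\R:\ b^2=\varrho(x)\}.
\]
This is a smooth closed surface of genus $g$. By Whitney's theorem on even
functions, the smooth functions on $\Sigma$ which are even in $b$ are exactly the
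smooth functions of $x\in D$. For small $a>0$ the map
\[
Y(a;x,b)=\big(x+a^2N(x),\,2ab\big),\qquad(x,b)\in\Sigma,
\]
parametrizes a neighborhood of $D$ with $D$ removed. Adding $\{a=0\}$ to
$\R^3\setminus D$ we obtain a smooth manifold $M$ with boundary $\Sigma$. Near
$\Gamma$ we have $t+iz=(a+ib)^2$ and, with $\jmath=|\partial_sx|$,
\begin{equation}\label{lap}
4(a^2+b^2)\Delta=\partial_a^2+\partial_b^2
+2\frac{\partial_t\jmath}{\jmath}(a\partial_a-b\partial_b)
+4(a^2+b^2)(\jmath^{-1}\partial_s)^2 .
\end{equation}
Let $\mathcal R$ be the class of functions $f$ with bounded support which are
smooth on $M$ away from $\{a=b=0\}$, and for which $(a^2+b^2)f$ is smooth near
this set. The next lemma is a form of the known regularity theory for slit domains
\cite{CDD,DS}.

\begin{lemma}\label{slit}
Let $f\in\mathcal R$ and $\phi\in C^\infty(\Sigma)$. The problem $\Delta U=f$ in
$M$, $U=\phi$ on $\Sigma$, $U\to0$ at infinity, has a unique solution of finite
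energy. It belongs to $C^\infty(M)$, and this regularity statement is local.
\end{lemma}

\begin{proof}
Subtracting an extension of $\phi$ we may assume $\phi=0$. Near $\Gamma$ the
volume element is $4(a^2+b^2)\jmath\,da\,db\,ds$, and the Dirichlet integral is
comparable to
\[
\int\big(U_a^2+U_b^2+(a^2+b^2)U_s^2\big)\,da\,db\,ds .
\]
By Poincar\'e's inequality in $a$, $f$ and its $s$-derivatives define bounded
functionals on the energy space. This gives existence and uniqueness. Difference
quotients in $s$ show that every $\partial_s^iU$ has finite energy near $\Gamma$.
Now differentiate the equation in $s$, and regard \eqref{lap} as a Dirichlet
problem for $\partial_a^2+\partial_b^2$ in the half-plane $a>0$. If all
$\partial_s^iU$ are locally in $L^2_sH^l_{a,b}$, then they are all locally in
$L^2_sH^{l+1}_{a,b}$. The lemma follows by induction on $l$.
\end{proof}

In particular $W\in C^\infty(M)$. By (T1), $\nabla_xu_0$ has finite energy near
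$D$ and vanishes on $D$, so also $\nabla_xW\in C^\infty(M)$. On $\Sigma$ we have
$\partial_au_0=2b\,\partial_zu_0=-\sqrt\varrho\,\sigma$. Together with (T2) and
Proposition \ref{disc}, this gives
\begin{equation}\label{alpha0}
\alpha_0:=\frac{\sigma}{4\sqrt\varrho}\ \text{ is smooth and positive on }D,
\qquad\partial_a\partial_tu_0>0\ \text{ on }\Gamma .
\end{equation}

We will also need to shift the edge. For a small function $\tau$ on $\Gamma$ let
$n_\tau$ be the normal of the curve $x_\Gamma+\tau n$, and let
\[
T_\tau(x)=x+\chi(t)\big(\tau n+t(n_\tau-n)\big).
\]
Here $\chi$ is a fixed cutoff equal to one near $t=0$, with support so small that
$T_\tau$ is the identity near the $P_j$. We let $T_\tau$ act on $\R^3$ preserving
$z$, and we denote by $\Delta_\tau$ the pullback of $\Delta$. Since $T_\tau$ takes
Fermi coordinates to Fermi coordinates, $\Delta_\tau$ has the form \eqref{lap}
with another $\jmath$. Thus $\Delta_\tau-\Delta$ maps $C^\infty(M)$ into
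$\mathcal R$.

\subsection{Formal expansion of the figure}

We write
\[
h=\omega^2=\ve^3,\qquad\tfrac43\pi\beta^3=m .
\]
The figure will depend on $\ve$ and on a small displacement $\delta$ of the moons.
The first moon is
\[
B_1=\{(d+\delta)\xi_1+\ve r\theta:\ \theta\in S^2,\ 0\leq r<\beta+\psi(\theta)\}.
\]
Here $\psi$ is even in $\theta_2$ and $\theta_3$ and orthogonal to $\theta_1$. The
other moons are obtained by rotation.

The layer $\Omega_0$ is bounded by the image under $T_\tau\circ Y$ of the graph
$a=h\alpha(x)$, where $\alpha$ is a smooth positive function on $D$. We extend
$\alpha$ smoothly to $\R^2$. Then $\partial\Omega_0$ is parametrized by
\begin{equation}\label{param}
\Sigma\ni(x,b)\longmapsto\big(A(x),\,2h\alpha(x)b\big),\qquad
A(x)=T_\tau(x+h^2\alpha^2N),
\end{equation}
and $\Omega_0=\{z^2<h^2q(x)\}$ with $q=(4\alpha^2\varrho)\circ A^{-1}$.

We look for $h^{-1}V_\Omega+\frac12|x|^2-1$ separately inside and outside
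$\Omega_0$. Inside it should be a function $p$ with $\Delta p=2-h^{-1}$ which
vanishes on the boundary. Put $\bar z=z/h$ and
\begin{equation}\label{p}
p=\frac{1-2h}{2h}\,(h^2q-z^2)\,\Theta,\qquad
\Theta=1+\sum_{i\geq1}h^{2i}\Theta_i(x,\bar z^2).
\end{equation}
The equation becomes
$(\partial_{\bar z}^2+h^2\Delta_x)[(q-\bar z^2)\Theta]=-2$. Every even polynomial
in $\bar z$ is the second derivative of a unique even polynomial divisible by
$q-\bar z^2$. So the $\Theta_i$ are determined recursively, and they are
polynomials in $\bar z^2$, in $q$ and in the derivatives of $q$.

Outside, we write the potential of $\Omega_0$ as $hU\circ T_\tau^{-1}$, where
$U\in C^\infty(M)$ vanishes at infinity, and we set
\[
u=U+\Big(h^{-1}\sum_jV_{B_j}+\tfrac12|x|^2-1\Big)\circ T_\tau .
\]
The equations for $U,\tau,\alpha,\psi$ and a Lagrange multiplier $\lambda$ are
\begin{align}
\Delta_\tau U&=0&&\text{in }M,\label{E1}\\
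u&=0&&\text{on }\{a=h\alpha\},\label{E2}\\
\partial_au&=(1-2h)\,\Theta\,\alpha\,
\big(h^2N\cdot\nabla(q\circ T_\tau)-4\varrho\big)
&&\text{on }\{a=h\alpha\},\label{E3}\\
\ve u&=\tfrac13\beta^2+\lambda\theta_1&&\text{on }\partial B_1.\label{E4}
\end{align}
The right side of \eqref{E3} is $\partial_a(p\circ T_\tau\circ Y)$. Thus
\eqref{E2} and \eqref{E3} say that the inner and outer functions have the same
Cauchy data.

No negative power of $\ve$ occurs in this system. To see this, let
$\widehat B=\{r\theta:r<\beta+\psi\}$. Away from $P_1$,
\[
h^{-1}V_{B_1}(X)=\int_{\widehat B}G\big(X-(d+\delta)\xi_1-\ve X'\big)\,dX',
\]
while on $\partial B_1$ the term $\ve h^{-1}V_{B_1}$ equals
$V_{\widehat B}((\beta+\psi)\theta)$. The system therefore makes sense for formal
power series in $(\ve,\delta)$.

\begin{lemma}\label{formal}
System \eqref{E1}--\eqref{E4} has a solution $(U,\tau,\alpha,\psi,\lambda)$ in
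formal power series in $(\ve,\delta)$, with smooth symmetric coefficients and
constant term $(W,0,\alpha_0,0,0)$. Moreover
\begin{equation}\label{lambda}
\lambda=\ve^2\beta\big(F'\delta+\mathcal O(\ve)+\mathcal O(\delta^2)\big).
\end{equation}
\end{lemma}

\begin{proof}
The constant term solves the system at $\ve=\delta=0$. To continue by induction on
the degree, it suffices to solve the linearized system at this point for arbitrary
symmetric data in
$\mathcal R\times C^\infty(D)\times C^\infty(D)\times C^\infty(S^2)$. We denote
variations by dots.

The linearization of \eqref{E4} involves only $\dot\psi$ and $\dot\lambda$. In
spherical harmonics it is
\[
\sum_{l\neq1}\beta\Big(\frac1{2l+1}-\frac13\Big)\dot\psi_l-\dot\lambda\theta_1,
\]
which is invertible. Next we take $\dot\tau=0$ and solve the linearizations of
\eqref{E1} and \eqref{E2} by Lemma \ref{slit}. There remains an equation
\[
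\partial_a\dot u+4\varrho\,\dot\alpha=\phi\quad\text{on }\Sigma .
\]
It has a smooth solution $\dot\alpha$ provided that $\partial_a\dot u=\phi$ on
$\Gamma$.

To arrange this, take any $\dot\tau$, and let $\Xi$ be the corresponding variation
of $T_\tau$. This is a horizontal vector field. The function
$\dot U=\Xi\cdot\nabla W$ lies in $C^\infty(M)$, and $(\dot U,\dot\tau)$ solves
the homogeneous linearization of \eqref{E1}. It gives
$\dot u=\Xi\cdot\nabla u_0$, which vanishes on $\Sigma$ and satisfies
$\partial_a\dot u=\dot\tau\,\partial_a\partial_tu_0$ on $\Gamma$. By
\eqref{alpha0}, adding such a solution lets us prescribe $\partial_a\dot u$ on
$\Gamma$. This completes the induction.

Let $u^{\rm reg}=u-h^{-1}V_{B_1}$. Its contribution to \eqref{E4} is
\[
\ve u^{\rm reg}+\ve^2(\beta+\psi)\theta_1\partial_{x_1}u^{\rm reg}
+\mathcal O(\ve^3),
\]
where the coefficients are evaluated at $(d+\delta)\xi_1$. Hence, modulo $\ve^2$,
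$\psi$ is a constant of order $\ve$ and $\lambda=0$. At the next order
$\lambda=\ve^2\beta\,\partial_{x_1}u^{\rm reg}+\mathcal O(\ve^3)$. At $\ve=0$ the
coefficient of $\delta$ in $u$ has the form $v_0+\Xi\cdot\nabla u_0$, by
uniqueness in Lemma \ref{slit}, and $\Xi=0$ near $P_1$. So at $\ve=0$ we have
$\partial_{x_1}u^{\rm reg}=F+F'\delta+\mathcal O(\delta^2)$. Since $F=0$, this is
\eqref{lambda}.
\end{proof}

\section{Figures of equilibrium near the disc}

\subsection{Reduction to an equation on the approximate surface}

Fix a large integer $J$, and truncate all the series above, including $\Theta$, at
degree $J$. Since $F'\neq0$, by \eqref{lambda} there is a polynomial $\delta(\ve)$
with $\delta(0)=0$ and $\lambda(\ve,\delta(\ve))=\mathcal O(\ve^J)$. Unless we say
otherwise we take $\delta=\delta(\ve)$, and $\Omega=\Omega_0\cup\bigcup_jB_j$
denotes the resulting approximate figure, with outer normal $\nu$.

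We call a quantity \emph{moderate} if it is $\mathcal O(\ve^{-C})$ and
\emph{negligible} if it is $\mathcal O(\ve^{J/2-C})$. In both cases the exponent
$C$ must be independent of $J$, while the implied constant may depend on $J$. The
function $q$ is uniformly smooth and $|\nabla q|\geq c$ on $\{q=0\}$. Hence, after
dilation by $h^{-2}$, the surface $\partial\Omega$ is uniformly smooth, has a
tubular neighborhood of fixed width, and has moderate area. The constants in the
standard estimates for volume and layer potentials on $\Omega$ are therefore
moderate.

Let
\[
\Phi_\Omega=V_\Omega+h\big(\tfrac12|x|^2-1\big),\qquad
\widetilde\Phi=\begin{cases}hp&\text{in }\Omega_0,\\
hu\circ T_\tau^{-1}&\text{outside }\Omega_0 .\end{cases}
\]
Outside $\Omega_0$ we have $a\geq ch$, so the parabolic coordinates have moderate
derivatives of any fixed order there. The difference $\Phi_\Omega-\widetilde\Phi$
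vanishes at infinity and is harmonic outside a fixed bounded set. By construction,
its Laplacian on either side of $\partial\Omega_0$ and the jumps of its Cauchy
data across $\partial\Omega_0$ are $\mathcal O(\ve^{J-C})$ in $C^3$. Green's
formula gives
\begin{equation}\label{error}
\Phi_\Omega-\widetilde\Phi=\mathcal O(\ve^{J-C})\quad\text{in $C^2$ on either side
of }\partial\Omega_0 .
\end{equation}
This holds uniformly for $|\delta-\delta(\ve)|\leq\ve$.

Let $\gamma=-\partial_\nu\widetilde\Phi$, computed from the inside, be the
approximate surface gravity. On $\partial B_j$ we have
$\gamma=\ve(\beta/3+\mathcal O(\ve))$. On $\partial\Omega_0$, \eqref{p} gives
$ch^2\leq\gamma\leq Ch$, and on each of the two faces
\begin{equation}\label{weight}
\frac{dS}{\gamma}=\frac{dx}{|\partial_z\widetilde\Phi|}
=\frac{dx}{(1-2h)\,\Theta\,h\sqrt q}.
\end{equation}

For a small symmetric $\varphi\in C^1(\partial\Omega)$ let $\Omega_\varphi$ be
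bounded by the normal graph of $\varphi$. Put $c_\ve=0$ on $\partial\Omega_0$ and
$c_\ve=\ve^2\beta^2/3$ on the $\partial B_j$. We will solve
\begin{equation}\label{NL}
\mathcal F(\varphi):=\Phi_{\Omega_\varphi}(X+\varphi\nu)-c_\ve=0,
\qquad X\in\partial\Omega .
\end{equation}
The relevant linear operator is
\[
L\varphi=S\varphi-\gamma\varphi,\qquad
S\varphi=\int_{\partial\Omega}G(\cdot-X')\varphi(X')\,dS(X').
\]

\begin{lemma}\label{nonlinear}
On a ball of radius $\ve^C$ in $C^1(\partial\Omega)$ the map $\mathcal F$ is
smooth, takes values in $C^1(\partial\Omega)$, and has a moderate second
derivative. Both $\mathcal F(0)$ and $\mathcal F'(0)-L$ are negligible. Moreover,
there is a uniformly bounded symmetric function $\mathcal Z$ such that, up to a
negligible error,
\begin{equation}\label{jacobi}
L\mathcal Z=0\ \text{ on }\partial\Omega_0,\qquad
L\mathcal Z=\ve^4\big(\beta F'+\mathcal O(\ve)\big)\theta_1\ \text{ on }
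\partial B_1 .
\end{equation}
\end{lemma}

\begin{proof}
Extend $\varphi\nu$ to a vector field $E\varphi$ on $\R^3$, where $E$ is a linear
operator with moderate norm in $C^1$. With $T=\mathrm{id}+E\varphi$,
\begin{equation}\label{pull}
V_{T\Omega}(TX)=\int_\Omega G(TX-TX')\det\nabla T(X')\,dX'.
\end{equation}
Writing $G(X)=(4\pi)^{-1}(X\cdot X)^{-1/2}$, we see that the right side makes
sense for complex $\varphi$ with $\|E\varphi\|_{C^1}\leq\frac1{10}$. The integrand
and its $X$-gradient are bounded by $C|X-X'|^{-1}$ and $C|X-X'|^{-2}$. So
$\mathcal F$ is bounded and holomorphic with values in $C^1$, and Cauchy's
estimates give the first claim. The second follows from \eqref{error}, \eqref{E4}
and the formula $\mathcal F'(0)\varphi=S\varphi+(\partial_\nu\Phi_\Omega)\varphi$.

Let $\mathcal Z$ be the normal velocity of $\partial\Omega$ when $\delta$ varies
and $\ve$ is fixed. Consider $\Phi_\Omega$ on $\partial\Omega_0$ and
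$\Phi_\Omega-c_\ve-\ve^2\lambda\theta_1$ on $\partial B_1$, pulled back to
$\Sigma$ and $S^2$. For $|\delta-\delta(\ve)|\leq\ve$ these functions are
$\mathcal O(\ve^{J-C})$. By \eqref{pull}, with $T$ now describing the change of
$\delta$, their second $\delta$-derivatives are moderate. By interpolation their
first $\delta$-derivatives are negligible. At $\delta=\delta(\ve)$ the tangential
gradient of $\Phi_\Omega$ is negligible, so the $\delta$-derivative of the
pullback of $\Phi_\Omega$ is $L\mathcal Z$ up to a negligible error. Now
\eqref{jacobi} follows from \eqref{lambda}.
\end{proof}

\subsection{Linear theory}

On symmetric functions in $L^2(\partial\Omega)$ the operator
$\gamma^{-1/2}S\gamma^{-1/2}$ is compact and positive. Denote its eigenvalues by
$1/\mu_i$, where $\mu_1\leq\mu_2\leq\dots$. To invert $L$ we have to keep the
$\mu_i$ away from $1$. Equivalently, the $\mu_i$ are the eigenvalues of
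\begin{equation}\label{eig}
\int_{\R^3}\nabla v\cdot\nabla\phi=\mu\int_{\partial\Omega}v\phi\,\frac{dS}\gamma
\qquad\text{for all }\phi\in\dot H^1(\R^3),
\end{equation}
with $v\in\dot H^1(\R^3)$ symmetric. If $\varphi=\mu v/\gamma$, then $v=S\varphi$
and $L\varphi=(1-\mu)v$.

\begin{lemma}\label{conc}
Let $J$ be large. Let $\ve\to0$ along a sequence, and let $v$ solve \eqref{eig}
with $|\mu-1|\leq\ve^5$ and $\int|\nabla v|^2=1$. Then for every neighborhood
$\mathcal N$ of $D$ in $\R^3$,
\begin{equation}\label{local}
\int_{\R^3\setminus\mathcal N}|\nabla v|^2
+\sum_j\int_{\partial B_j}v^2\,\frac{dS}\gamma\longrightarrow0 .
\end{equation}
Moreover $\liminf\int|\nabla_xv|^2\geq c$, where $c>0$ does not depend on the
sequence.
\end{lemma}

\begin{proof}
\textbf{Step 1.} We begin with the moons. The functions
$\hat v(X)=\ve^{1/2}v((d+\delta)\xi_1+\ve X)$ have unit energy. Any weak limit
$\hat v_\infty$ is the single layer potential of $3\hat v_\infty/\beta$ on the
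sphere $|X|=\beta$. Its trace is therefore a spherical harmonic of degree one, and
by symmetry a multiple of $\theta_1$.

We exclude this mode by pairing with $\mathcal Z$. We have
\[
\int_{\partial\Omega}\varphi\,L\mathcal Z\,dS
=(1-\mu)\int_{\partial\Omega}v\mathcal Z\,dS=\mathcal O(\ve^5).
\]
By \eqref{jacobi}, and since $\|\varphi\|_{L^1}$ is moderate, the left side equals
\[
\ve^{9/2}\Big(3g\beta^2F'\int_{S^2}\hat v_\infty(\beta\theta)\,\theta_1\,d\theta
+o(1)\Big).
\]
As $F'\neq0$, we get $\hat v_\infty=0$. By compactness of the trace, the sum in
\eqref{local} tends to zero.

\medskip\noindent
\textbf{Step 2.} By \eqref{eig} and \eqref{weight},
$\int_{\{q>0\}}v(x,h\sqrt q)^2\,dx\leq Ch$. So any weak limit of $v$ in $\dot H^1$
vanishes on $D$. It is harmonic off $D$, because points are removable, and hence
it is zero. Thus $v\to0$ in $L^2_{\rm loc}$. Now test \eqref{eig} with $\chi^2v$,
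where $\chi$ vanishes near $D$, equals one outside $\mathcal N$, and is constant
near infinity. Together with Step 1 this gives \eqref{local}.

\medskip\noindent
\textbf{Step 3.} Let $\mathcal N'$ be a small fixed neighborhood of $D$ in $\R^2$,
at positive distance from the $P_j$, and let $w=\partial_zv$. In view of
\eqref{local} it remains to prove
\begin{equation}\label{hardy}
\int_{\mathcal N'\times\R}w^2\leq C\int_{\R^3}|\nabla_xv|^2 .
\end{equation}
Let $\rho$ be the distance to $\partial\Omega$. Off $\partial\Omega$ we have
$\nabla_xw=\partial_z\nabla_xv$ and $\partial_zw=-\operatorname{div}_x\nabla_xv$.
Caccioppoli's inequality for the harmonic functions $\partial_{x_i}v$ therefore
gives
\begin{equation}\label{cacc}
\int_{\R^3\setminus\partial\Omega}\rho^2|\nabla w|^2\leq C\int|\nabla_xv|^2 .
\end{equation}

Put $z_*=h\sqrt{q_+}$. Suppose first that $x\in\mathcal N'$ is at distance at
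least $h^2$ from $\{q=0\}$. Then $|z_*(x)-z_*(x')|\leq C|x-x'|$ for all $x'$, and
so $\rho(x,z)\geq c\,\big||z|-z_*(x)\big|$. Hardy's inequality gives
\[
\int_{z_*}^\infty w^2\,dz\leq4\int_{z_*}^\infty(z-z_*)^2w_z^2\,dz,\qquad
\int_0^{z_*}w^2\,dz\leq4\int_0^{z_*}(z_*-z)^2w_z^2\,dz .
\]
For the second inequality we used that $w$ is odd in $z$. By \eqref{cacc}, these
vertical lines contribute at most $C\int|\nabla_xv|^2$ to \eqref{hardy}.

For the remaining strip we use horizontal segments. Let $(t,s)$ now be Fermi
coordinates of $\{q=0\}$, with $t>0$ where $q<0$. For fixed $(s,z)$, the segment
$|t|<h^2$ meets $\partial\Omega$ in at most one point $t_0\leq0$. If there is such
a point, we cover the segment by the intervals $(t_0,2h^2)$ and $(-2h^2,t_0)$.
Otherwise we put $t_0=-h^2$ and use only the first interval.

On each of these intervals $\rho\geq c|t-t_0|$. Indeed, where $|t|,|z|\leq Ch^2$
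the surface is a uniformly Lipschitz graph $t=t(s,z)$, and for larger $|z|$ we
have $\rho\geq ch^2$. Each interval $I$ has length at most $3h^2$, and it ends
with a piece $I'$ of length $h^2$ on which $|t|\geq h^2$. Hardy's inequality in
the form
\[
\int_Iw^2\,dt\leq C\int_I(t-t_0)^2w_t^2\,dt+C\int_{I'}w^2\,dt
\]
then bounds the contribution of the strip by \eqref{cacc} and by the part already
estimated. This proves \eqref{hardy}.
\end{proof}

\begin{lemma}\label{speed}
The functions $\mu_i(\ve)$ are locally Lipschitz. For small $\ve$ we have
$\mu_i'(\ve)\geq c/\ve$ at almost every $\ve$ for which
$|\mu_i(\ve)-1|\leq\ve^5$.
\end{lemma}

\begin{proof}
We use $\log h$ as the parameter, so that $h\partial_h=\frac\ve3\partial_\ve$.
There is a symmetric, compactly supported and uniformly Lipschitz vector field
$\mathcal X$ whose flow carries the parametrizations of $\partial\Omega$ to one
another. On the moons the velocity is $\mathcal O(\ve)$, and we cut it off at
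scale $\ve$. In a fixed neighborhood $\mathcal N$ of $D$ we use formula
\eqref{param} for all $(x,b)$. Since $A$ and $\alpha$ are smooth in $\ve$, this
gives
\[
\mathcal X=z\,\partial_z+\mathcal O(\ve)\quad\text{in }C^1(\mathcal N).
\]
By \eqref{weight}, the logarithmic derivative of $dS/\gamma$ along the flow is
$-1+\mathcal O(\ve)$ on $\partial\Omega_0$. On the $\partial B_j$ it is bounded.

After pulling back by the flow, \eqref{eig} is an eigenvalue problem for a smooth
family of forms on a fixed space. Thus the $\mu_i$ are locally Lipschitz. Where
$\mu_i$ is differentiable, its derivative is that of the Rayleigh quotient at some
normalized eigenfunction $v$, see \cite{Ka}. Hence
\[
h\partial_h\log\mu_i=\int\big(|\nabla v|^2\operatorname{div}\mathcal X
-2\nabla\mathcal X[\nabla v,\nabla v]\big)
-\mu_i\int_{\partial\Omega}v^2\,h\partial_h\Big(\frac{dS}\gamma\Big).
\]
By \eqref{local}, the right side equals
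\[
1-2\int(\partial_zv)^2+1+o(1)=2\int|\nabla_xv|^2+o(1).
\]
The claim now follows from the last assertion of Lemma \ref{conc}.
\end{proof}

\begin{proposition}\label{inverse}
There is $C_0$, independent of $J$, with the following property. Let $k_0\geq5$,
and let $\ve_0$ be small. For all $\ve\in[\ve_0,2\ve_0]$ outside a set of measure
$\mathcal O(\ve_0^{k_0-C_0})$, the operator $L$ is invertible on the symmetric
functions in $C^1(\partial\Omega)$, and
$\|L^{-1}\|=\mathcal O(\ve^{-k_0-C_0})$.
\end{proposition}

\begin{proof}
The number of $\mu_i\leq2$ is at most
$16\operatorname{tr}(\gamma^{-1/2}S\gamma^{-1/2})^4$. This is moderate, since the
kernel of the square of the operator has only a logarithmic singularity. By Lemma
\ref{speed}, each $\mu_i$ satisfies $|\mu_i-1|<\ve_0^{k_0}$ on at most one
subinterval of $[\ve_0,2\ve_0]$, of length at most $2\ve_0^{k_0}$. We remove these
intervals. For the remaining $\ve$, the spectral theorem bounds $L^{-1}$ on $L^2$
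by $\mathcal O(\ve^{-k_0-C})$.

The operator $S$ maps $L^2\to L^4$, $L^4\to C^{1/4}$ and $C^{1/4}\to C^1$ with
moderate norms. Applying the identity $\varphi=(S\varphi-L\varphi)/\gamma$ three
times gives the bound in $C^1$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Take $D$, $\sigma$ and $P_j$ from Proposition \ref{disc}. Choose
$k_0=C_0+2k+5$, and then choose $J$ large. Apply Proposition \ref{inverse} on all
small dyadic intervals, and let $\mathcal W$ consist of the numbers
$\omega=\ve^{3/2}$ for which $\ve$ has not been removed. Then
$|(0,t)\setminus\mathcal W|=\mathcal O(t^k)$.

Let $\omega\in\mathcal W$. By Lemma \ref{nonlinear}, $\mathcal F'(0)$ is
invertible and its inverse has norm $\mathcal O(\ve^{-k_0-C_0})$. Consider the map
\[
\varphi\longmapsto\varphi-\mathcal F'(0)^{-1}\mathcal F(\varphi)
\]
on the symmetric functions with $\|\varphi\|_{C^1}\leq\ve^{J/4}$. It moves the
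origin by $\mathcal O(\ve^{J/2-k_0-C})$, and its Lipschitz constant is
$\mathcal O(\ve^{J/4-k_0-C})$, with $C$ independent of $J$. For $J$ large and
$\ve$ small it is therefore a contraction of this ball. Its fixed point solves
\eqref{NL}, so $\Omega_\varphi$ solves \eqref{eq}.

The function $\Phi_{\Omega_\varphi}$ is locally of class $C^{1,1/2}$. Its gradient
does not vanish on $\partial\Omega_\varphi$, because $\gamma\geq ch^2$ and $J$ is
large. So $\partial\Omega_\varphi$, which is locally a level set, is of class
$C^{1,1/2}$. The potential of a $C^{l,1/2}$ domain is of class $C^{l+1,1/2}$ up to
the boundary, and by induction $\partial\Omega_\varphi$ is smooth.

Finally, $\partial\Omega_\varphi$ is a normal graph over $\partial\Omega$, which
consists of a copy of $\Sigma$ and of $g$ spheres. The thickness of $\Omega_0$ is
$2h\sqrt q$, and $2\sqrt{q_+}\to4\alpha_0\sqrt{\varrho_+}=\sigma$ uniformly. Also
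$|B_j|/h\to m$, and $B_j$ shrinks to $P_j$. Since $|\varphi|\leq\ve^{J/4}$, the
limits in the theorem hold for $\Omega_\varphi$. \qed

\end{document}
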